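\documentclass[11pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\topic}[1]{\vspace{0.2cm}\noindent{\bf #1:}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\diag}{\mathrm{diag}}

\title{Linear Time Dimension Reduction and Structured Sparse Recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tree-sparse signal with $k$ nonzero entries in dimension $n$ can be robustly recovered from $O(k)$ linear measurements. The standard recovery algorithms alternate between projecting onto the model and multiplying by the measurement matrix. Huang et al.~\cite{HJLW} gave linear time projections, which left the matrix as the bottleneck. The same bottleneck limits fast Johnson--Lindenstrauss (JL) transforms, whose cost has been tied to that of a Fourier transform.

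In this paper, we remove it whenever the target dimension is at most $n^{1-\gamma}$, for any fixed $\gamma>0$. We construct a JL transform with the \emph{optimal} number of rows that can be applied to any vector in $O(n)$ time. The constant in the running time depends on neither the distortion nor the failure probability. The main step is an exact algorithm: \emph{any} $n^{1-\gamma}$ prescribed coefficients of the Walsh--Hadamard transform of length $n$ can be computed with $O(n)$ arithmetic operations. As corollaries, we obtain restricted isometries with the optimal number of rows and linear time multiplication, and we recover tree-sparse signals from $O(k)$ measurements in $O(n)$ time per bit of accuracy. Our circuits rely on cancellation, and we show that this is unavoidable: a circuit that is insensitive to small relative errors needs size $\Omega(n\log k)$ to compute a restricted isometry of order $k$ with at most $n/12$ rows.
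\end{abstract}

\section{Introduction}
\label{sec:intro}

We study the running time of \emph{robust sparse recovery}. An unknown sparse vector $x\in\R^n$ is observed through $y=Ax+e$, where $A$ has $m\ll n$ rows and $e$ is arbitrary noise. We want to compute $\hat x$ with $\|x-\hat x\|=O(\|e\|)$. Ideally, $m$ is as small as it is for a Gaussian matrix, and both measuring and decoding take about as long as reading $x$. Throughout, $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a matrix. We write $x_\Omega$ for the vector that agrees with $x$ on $\Omega$ and vanishes elsewhere.

\topic{Measurement Matrices}
Following Baraniuk et al.~\cite{BCDH}, a \emph{model} is a family $\M$ of subsets of $[n]$. A signal belongs to the model if its support is contained in a member of $\M$. Recovery algorithms ask for the following property of $A$.

\begin{defn}[Model-RIP \cite{BCDH}]
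A matrix $A$ has the $(\M,\delta)$-restricted isometry property (RIP) if
$(1-\delta)\|x\|^2\le\|Ax\|^2\le(1+\delta)\|x\|^2$ for every signal $x$ in the model $\M$. If $\M$ consists of all sets of size at most $k$, we call this the $(k,\delta)$-RIP.
\end{defn}

Such matrices are obtained from JL transforms~\cite{JL,BDDW}, the basic tool for reducing the dimension of Euclidean data.

\begin{defn}[JL Transform]
\label{def:jl}
A random matrix $A$ with $n$ columns is an $(\eps,t)$-JL transform if there is an event $\calE$ of probability at least $1-1/n$ such that, for every $x\in\R^n$,
\[
\Pr\Big[\,\big|\|Ax\|-\|x\|\big|>\eps\|x\| \;\Big|\; \calE\Big]\le \exp(-t).
\]
\end{defn}

The event $\calE$ does not depend on $x$, so a union bound pays for it only once. With $t=3\ln P$, all distances among $P$ given points are preserved up to a factor $1\pm\eps$ with probability at least $1-1/n-1/P$. A dense random matrix needs $m=O(t/\eps^2)$ rows, and this is optimal in the range we consider~\cite{JW,LN}. Applying it takes $\Theta(mn)$ time. Starting with Ailon and Chazelle~\cite{AC}, faster constructions have been built on Fourier-type transforms, with $O(n\log n)$ or $O(n\log m)$ as the target running time. Ailon and Liberty~\cite{AL09} raised the problem of proving a superlinear lower bound, in particular for $m=n^{\Omega(1)}$. We show that there is no such bound for $m\le n^{1-\gamma}$.

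\subsection{Tree Sparsity Model and Computation Model}
\label{sec:model}

\topic{Tree Sparsity Model}
Identify $[n]$ with the nodes of a complete rooted tree of constant arity. The model $\T_k$ consists of the subtrees that contain the root and have at most $k$ nodes. The recovery framework of Hegde, Indyk and Schmidt~\cite{HIS15} accesses a model through two oracles.

\begin{defn}[Head and Tail Oracles \cite{HIS15}]
Given $z\in\R^n$, a $c_H$-head oracle for $\M$ returns $\Gamma\in\M$ with $\|z_\Gamma\|\ge c_H\max_{\Omega\in\M}\|z_\Omega\|$. A $c_T$-tail oracle returns $\Gamma\in\M$ with $\|z-z_\Gamma\|\le c_T\min_{\Omega\in\M}\|z-z_\Omega\|$.
\end{defn}

Huang et al.~\cite[Theorem 9]{HJLW} showed that for all constants $c_H<1<c_T$, both oracles for $\T_k$ run in $O(n)$ time; the tail oracle requires $k\le n^{1-\gamma}$ for a fixed $\gamma>0$. Their recovery algorithm uses $O(k)$ measurements. It nevertheless takes time
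\begin{equation}
\label{eq:old}
O\Big(\big(n\log n+k^2\log n\,\log^2(k\log n)\big)\log\frac{\|x\|}{\|e\|}\Big),
\end{equation}
because every iteration multiplies by $A$ and $A^\top$.

\topic{Computation Model}
A \emph{linear circuit} is a sequence of gates, each computing $av+a'v'$, where $v,v'$ are inputs or earlier gates and $a,a'$ are constants. Its size is the total number of gates, inputs and outputs. It is an \emph{integer circuit} if all constants are integers. Reversing the wires turns a circuit of size $S$ for a matrix into a circuit of size $O(S)$ for its transpose, in $O(S)$ time. This is the \emph{transposition principle}; see~\cite[Chapter 13]{BCS}.

Our circuits are constructed on a RAM with $O(\log n)$-bit words, where drawing a random word takes unit time. For real signals we count arithmetic operations and comparisons. The speed of our circuits does not come from unbounded precision. An integer circuit can be run modulo a power of two. Hence, if its inputs and outputs are integers of $O(\log n)$ bits, it can be evaluated exactly with $O(1)$ word operations per gate.

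\subsection{Our Contributions and Techniques}

In all of our upper bounds, $\gamma\in(0,1)$ is an arbitrary fixed constant. Hidden constants may depend on $\gamma$ and on the arity of the tree, and on nothing else. They are large, and we make no claim of practicality.

\topic{Partial Walsh--Hadamard Transform}
Let $n=2^\ell$. The Walsh--Hadamard matrix $W$ has rows and columns indexed by the subsets of $[\ell]$, with $W_{a,u}=(-1)^{|a\cap u|}$. Let $W_I$ be its restriction to a set $I$ of rows. The pruned fast transform multiplies by $W_I$ in $O(n\log|I|)$ time~\cite{AL09}. We remove the logarithm.

\begin{thm}[Linear time partial Walsh--Hadamard transform]
\label{thm:wht}
For every set $I$ of at most $n^{1-\gamma}$ rows, the matrices $W_I$ and $W_I^\top$ have integer circuits of size $O(n)$. Given $I$, these circuits can be constructed deterministically in $O(n)$ time.
\end{thm}

\topic{Main Techniques for the Partial Transform}
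We reduce the problem to evaluating a multilinear polynomial of degree at most $(1/2-\alpha)\ell$ at all points of $\{0,1\}^\ell$, where $\alpha>0$ is a constant. Split the variables into $q$ blocks of constant size. Every monomial has unusually low degree in a constant fraction of the blocks. If one block served all monomials, we could recurse on a much smaller instance. In general, of course, different monomials need different blocks.

We resolve this by evaluating $q$ polynomials together and passing their coefficients through an erasure code. For each monomial, we treat its unsuitable blocks as erasures. This rewrites the $q$ polynomials as fixed linear combinations of $O(q)$ new ones, each of which has one block that serves all of its monomials. The code has a circuit of linear size, so undoing it costs $O(1)$ per value. The total size of the instances halves at every level of the recursion. Section~\ref{sec:wht} gives the details.

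\topic{Dimension Reduction}
Theorem~\ref{thm:wht} lets us shrink the dimension by a polynomial factor in linear time. After that, we can afford polylogarithmic overhead per coordinate to reach the optimal dimension. In Section~\ref{sec:jl} we obtain our main result in this way.

\begin{thm}[Linear time JL transform of optimal dimension]
\label{thm:jl}
Let $\eps\in(0,1/2]$ and $t\ge1$ satisfy $t/\eps^2=O(n^{1-\gamma})$. There is an $(\eps,t)$-JL transform $A$ with at most $Ct/\eps^2$ rows, where $C$ is an absolute constant, such that $A$ and $A^\top$ can be applied to any vector in $O(n)$ time.

More precisely, $A$ is a scalar multiple of an integer matrix with entries of magnitude $n^{O(1)}$. This integer matrix and its transpose have integer circuits of size $O(n)$, which can be sampled in $O(n)$ time.
\end{thm}

\begin{corollary}
\label{cor:rip}
Let $\M$ be a model whose members have size at most $k$, and let $\delta\in(0,1)$. Suppose that $\delta^{-2}(k+\log|\M|)=O(n^{1-\gamma})$. In $O(n)$ time we can sample a matrix $A$ with $O(\delta^{-2}(k+\log|\M|))$ rows that has the $(\M,\delta)$-RIP with probability at least $1-1/n-\exp(-k)$. Both $A$ and $A^\top$ can be applied in $O(n)$ time.
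\end{corollary}

For plain sparsity and constant $\delta$, this gives the optimal $O(k\log(n/k))$ rows. Together with the oracles of~\cite{HJLW}, it makes each iteration of sparse recovery run in linear time.

\begin{corollary}
\label{cor:tree}
Let $k\le n^{1-\gamma}$. In $O(n)$ time we can sample a matrix $A$ with $O(k)$ rows, applicable in $O(n)$ time, such that the following holds with probability at least $1-1/n-\exp(-k)$. The matrix has the $(\T_{4k},1/30)$-RIP. For every signal $x$ in $\T_k$, every noise vector $e$ and every integer $i\ge1$, we can compute from $y=Ax+e$, in $O(in)$ time, a signal $\hat x$ in $\T_k$ with
\[
\|x-\hat x\|\le 2^{-i}\|x\|+20\|e\|.
\]
The same holds for all $k$-sparse signals, with $O(k\log(n/k))$ rows and the $(4k,1/30)$-RIP.
\end{corollary}

Thus the running time~\eqref{eq:old} drops to $O(n\log(\|x\|/\|e\|))$, over the whole range of $k$ for which it was proved in~\cite{HJLW}.

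\topic{A Lower Bound}
Our last result explains why algorithms in the style of the classical FFT stop at $n\log k$. Informally, a circuit has \emph{sensitivity} $\kappa$ if, on a $k$-sparse unit input, a relative error $\eta$ on any one wire moves the output by at most $\kappa\eta$. Section~\ref{sec:lower} gives the formal definition.

\begin{thm}
\label{thm:lower}
Let $A\in\R^{m\times n}$ have the $(k,1/2)$-RIP, where $m\le n/12$. Every circuit for $A$ with sensitivity $\kappa\le k/12$ has at least $\frac{n}{32\kappa}\ln\frac{k}{4\kappa}$ wires.
\end{thm}

\subsection{Related Work}

Ailon and Liberty~\cite{AL09} gave a JL transform of optimal dimension with running time $O(n\log m)$ for $m\le n^{1/2-\gamma}$. For all $m$, time $O(n\log n)$ is possible if one accepts polylogarithmically more rows~\cite{AL13,KW}. Further fast constructions of JL transforms and restricted isometries appear in~\cite{AR,NPW,JPSSS,Chiclana}; see also~\cite{SunXu}. Sparse transforms take $O(\eps mn)$ time on dense vectors~\cite{KN}. Linear time was known for $m=O(\log n)$~\cite{LZ}, and for input vectors that are already well spread~\cite{LAS}. To our knowledge, no $O(n)$ time transform was known with $t=n^{\Omega(1)}$, even with a suboptimal number of rows $m\le n/2$. For tree sparsity, the measurement matrices behind~\eqref{eq:old} come from~\cite{HIS14}.

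Alman and Williams~\cite{AW} showed that $W$ is the sum of a matrix of low rank and a sparse matrix. Our reduction to low-degree polynomials is a variant of their decomposition; what we add is a linear size circuit for the low-rank part. Alman and Rao~\cite{AlmanRao} used such decompositions to improve the leading constant of the full transform. Recently, the full discrete Fourier transform was computed with $O(n(\log n)^{1-10^{-13}})$ exact complex operations~\cite{OpenAI}, and the exponent has since been refined~\cite{YaoLiu}. These bounds remain superlinear, and we do not use them.

A multilinear polynomial of degree $r$ can be evaluated on $\{0,1\}^\ell$ with $O(r2^\ell)$ operations; see~\cite{BCC} for the binary case. The observation that a monomial of low degree avoids some block of variables is familiar from multiparty communication~\cite{BGKL} and share conversion~\cite{CDI}. Fosli et al.~\cite{FIKW} combined it with linear codes to amortize the \emph{communication} of homomorphic secret sharing. Our rewriting step is a version of that idea. We use it to save \emph{computation}, by means of Spielman's codes~\cite{Spielman} and a recursion.

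Superlinear lower bounds are known only in restricted models. Nelson and Nguyen~\cite{NN} bounded the sparsity of JL and RIP matrices. Fandina, H{\o}gsgaard and Larsen~\cite{FHL} proved an $\Omega(m\log m)$ bound for a class of JL algorithms with bounded coefficients, which is sublinear in our range. Ailon~\cite{Ailon} proved an $\Omega(n\log n)$ bound for well-conditioned computations of the Fourier transform. Theorem~\ref{thm:lower} uses a truncated version of his entropy potential.

\section{Partial Walsh--Hadamard Transform}
\label{sec:wht}

In this section, we prove Theorem~\ref{thm:wht}. We first construct the code, then use it to evaluate polynomials, and finally reduce the partial transform to polynomial evaluation.

\subsection{An Erasure Code over the Integers}

We need Spielman's code~\cite{Spielman}, with its distance amplified as in Alon et al.~\cite{ABNNR}. We include a proof because we use the code in transposed form and over $\Z$.

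\begin{lemma}
\label{lm:code}
For every constant $\theta\in(0,1)$ there is a constant $\Delta$ such that, for every $q\ge1$, we can construct in $q^{O(1)}$ time matrices $M_1,\dots,M_q\in\Z^{q\times\Delta}$ with the following properties.
\begin{enumerate}
\item The map $(z_1,\dots,z_q)\mapsto\sum_iM_iz_i$ is given by an integer circuit of size $O(q)$ with bounded constants.
\item Given $S\subseteq[q]$ with $|S|\ge\theta q$, we can compute in $q^{O(1)}$ time matrices $N_i\in\Z^{\Delta\times q}$, $i\in S$, with $\sum_{i\in S}M_iN_i=\Id$.
\end{enumerate}
\end{lemma}

\begin{proof}
The explicit lossless expanders of~\cite{CRVW} give a constant $\delta_0\in(0,1)$ and, for each power of two $r\ge2$, a bipartite multigraph with $r$ left vertices, $r/2$ right vertices and $O(r)$ edges, with the following property. For each set $Y$ of at most $\delta_0r$ left vertices, at least $2|Y|$ right vertices meet exactly one edge from $Y$. Let $X_r\in\Z^{(r/2)\times r}$ be its adjacency matrix. Fix a prime $p$, and let $\wt(x)$ count the coordinates of $x$ that are nonzero modulo $p$. Then
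\begin{equation}
\label{eq:unique}
\wt(x)\le\delta_0r\quad\Longrightarrow\quad\wt(X_rx)\ge2\,\wt(x).
\end{equation}

Define $E_r:\Z^r\to\Z^{4r}$ by $E_1(x)=(x,x,x,x)$ and
\[
E_r(x)=(x,\;z,\;X_{2r}z),\qquad\text{where } z=E_{r/2}(X_rx)\in\Z^{2r}.
\]
This map does not depend on $p$, and it takes $O(r)$ additions. We claim that $\wt(x)>0$ implies $\wt(E_r(x))>\delta_0r$. This is clear if $r=1$ or $\wt(x)>\delta_0r$. Otherwise $\wt(X_rx)>0$ by~\eqref{eq:unique}, so $\wt(z)>\delta_0r/2$ by induction. Then either $\wt(z)>\delta_0r$, or~\eqref{eq:unique} gives $\wt(X_{2r}z)>\delta_0r$. The claim follows.

Now let $r$ be the power of two in $[q,2q)$. Take an explicit regular graph of constant degree $\Delta'$ on $[4r]$ whose nontrivial normalized eigenvalues have magnitude at most $\sqrt{\delta_0\theta/8}$; see~\cite{HLW}. Partition its vertices into $q$ groups of sizes between $4$ and $8$. Let $\Gamma_i$ list the neighbors of group $i$, padded by repetitions to length $\Delta=8\Delta'$. For $x\in\Z^q$, append $r-q$ zeros and define $M_i^\top x$ to be the list of the coordinates of $E_r(x)$ indexed by $\Gamma_i$. The first property follows from the transposition principle.

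Let $|S|\ge\theta q$. The groups in $S$ contain at least a $\theta/2$ fraction of the vertices. By the expander mixing lemma, their neighborhoods miss at most a $\delta_0/4$ fraction of $[4r]$, that is, at most $\delta_0r$ coordinates. So if $M_i^\top x\equiv0\pmod p$ for all $i\in S$, the claim gives $x\equiv0\pmod p$. Hence the matrix $[M_i]_{i\in S}$ has rank $q$ modulo every prime. Its $q\times q$ minors have greatest common divisor $1$, so it has an integer right inverse. The entries of the $M_i$ have $O(q)$ bits, and the right inverse is found in polynomial time from the Hermite normal form~\cite{KB}.
\end{proof}

\subsection{A Linear Time Algorithm for Low-Degree Polynomials}

We identify points of $\{0,1\}^\ell$ with subsets of $[\ell]$ and write $u^T=\prod_{i\in T}u_i$. Thus $u^T=1$ if $T\subseteq u$, and $u^T=0$ otherwise.

\begin{thm}
\label{thm:eval}
Fix $\alpha\in(0,1/2)$. There is an integer circuit of size $O(2^\ell)$ that maps the coefficients of a multilinear polynomial in $\ell$ variables, of degree at most $(1/2-\alpha)\ell$, to its values at all points of $\{0,1\}^\ell$. It can be constructed in $O(2^\ell)$ time. The hidden constants depend only on $\alpha$.
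\end{thm}

Reduced modulo $2$, this circuit is a linear size encoder for the Reed--Muller code of that degree.

\topic{Parameters}
We may assume that $\ell$ is large. By Hoeffding's inequality, the number $\mu$ of monomials of degree at most $(1/2-\alpha)\ell$ satisfies $\mu\le2^\ell\exp(-2\alpha^2\ell)$. Any cost of the form $\mu\ell^{O(1)}$ is therefore $o(2^\ell)$.

Let $\Delta$ be the constant of Lemma~\ref{lm:code} for $\theta=\alpha/2$. Choose a constant integer $b$ with $\Delta\exp(-\alpha^2b/2)\le1/2$. Call a subset of a $b$-element set \emph{light} if it has at most $(1-\alpha)b/2$ elements, and let $h$ be the number of light subsets. Hoeffding's inequality gives $h\le2^b\exp(-\alpha^2b/2)$, so
\begin{equation}
\label{eq:half}
\Delta h\le 2^b/2.
\end{equation}
Set
\[
J=\lceil\log_2\ell\rceil,\qquad \ell_j=\ell-J-jb\quad(0\le j\le J),\qquad q=\lfloor\ell_J/b\rfloor.
\]
Since $\ell$ is large, $qb\ge(1-\alpha/2)\ell$. Let $M_1,\dots,M_q$ be the matrices of Lemma~\ref{lm:code}.

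A \emph{batch of level $j$} is a vector $P$ of $q$ multilinear polynomials in $\ell_j$ variables, each of degree at most $(1/2-\alpha)\ell$. The degree bound is the same at every level. We write $P(u)=\sum_Tc_Tu^T$, where each $c_T$ is a vector of length $q$. Let $B_1,\dots,B_q$ be the first $q$ consecutive blocks of $b$ variables, and define
\[
S(T)=\{i\in[q]: T\cap B_i\text{ is a light subset of }B_i\}.
\]

\begin{lemma}
\label{lm:light}
If $|T|\le(1/2-\alpha)\ell$, then $|S(T)|\ge\alpha q/2$.
\end{lemma}

\begin{proof}
Each block outside $S(T)$ contains more than $(1-\alpha)b/2$ elements of $T$. So the number of such blocks is at most
\[
\frac{(1-2\alpha)\ell}{(1-\alpha)b}\le\frac{(1-\alpha)\ell}{b}\le\frac{1-\alpha}{1-\alpha/2}\,q\le(1-\alpha/2)q.\qedhere
\]
\end{proof}

By Lemmas~\ref{lm:code} and~\ref{lm:light}, for each such $T$ we can compute integer matrices $N_{T,i}$ with
\begin{equation}
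\label{eq:inverse}
\sum_{i\in S(T)}M_iN_{T,i}=\Id.
\end{equation}

\topic{\textsf{BatchEval}$(P,j)$}
The procedure outputs $P(u)$ for all $u\in\{0,1\}^{\ell_j}$. If $j=J$, it substitutes one variable at a time in the usual way (Yates's algorithm), using $O(q\ell2^{\ell_J})$ gates. If $j<J$, it proceeds as follows.

\begin{description}
\item[Step 1:] For each $i\in[q]$, compute the coefficients of the vector of $\Delta$ polynomials
\[
Z_i(u)=\sum_{T:\ i\in S(T)}(N_{T,i}c_T)\,u^T.
\]
Every monomial of $Z_i$ meets $B_i$ in a light set. Grouping the monomials by that set gives
\begin{equation}
\label{eq:group}
Z_i(u)=\sum_{V\subseteq B_i\text{ light}}u^V\,Z_{i,V}(u\setminus B_i),
\end{equation}
where $Z_{i,V}$ involves only the $\ell_{j+1}$ variables outside $B_i$.

\item[Step 2:] The vectors $Z_{i,V}$ have $q\Delta h$ components in total. Renumber the variables of each component as $1,\dots,\ell_{j+1}$, preserving their order. Divide the components into $\Delta h$ batches of level $j+1$, and evaluate these recursively.

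\item[Step 3:] For each $u\in\{0,1\}^{\ell_j}$, compute $Z_1(u),\dots,Z_q(u)$ by~\eqref{eq:group}. Output $\sum_iM_iZ_i(u)$, using the circuit of Lemma~\ref{lm:code}.
\end{description}

\begin{lemma}
\label{lm:batch}
\textsf{BatchEval}$(P,0)$ is correct. It is an integer circuit of size $O(q2^{\ell_0})+\mu\ell^{O(1)}$, and it can be constructed within the same time bound.
\end{lemma}

\begin{proof}
Step 1 does not increase degrees, so the recursive calls are legal. Correctness follows from~\eqref{eq:inverse}:
\[
\sum_{i=1}^qM_iZ_i(u)=\sum_T\Big(\sum_{i\in S(T)}M_iN_{T,i}\Big)c_Tu^T=P(u).
\]

There are $(\Delta h)^j$ calls at level $j$. Since $(\Delta h)^J\le2^{bJ}\le(2\ell)^b$, there are $\ell^{O(1)}$ calls altogether. Step 1 therefore costs $\mu\ell^{O(1)}$ in total. At level $j$, Step 3 uses $O(q)$ gates per point, because $\Delta$ and $h$ are constants. By~\eqref{eq:half}, the number of points over all calls at level $j$ is
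\[
(\Delta h)^j\,2^{\ell_j}\le2^{-j}\,2^{\ell_0}.
\]
Summing over $j$, Step 3 costs $O(q2^{\ell_0})$. The calls at level $J$ cost $O(q\ell\,2^{-J}2^{\ell_0})=O(q2^{\ell_0})$.

It remains to consider the construction time. Step 1 needs $\ell^{O(1)}$ time per monomial and call, including the computation of the $N_{T,i}$. Every other gate is generated in constant time, since passing from $u$ to the index of $u\setminus B_i$ deletes one contiguous run of bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Substitute all $2^J$ possible values for the first $J$ variables. At cost $\mu\ell^{O(1)}$, we obtain $2^J$ polynomials in $\ell_0$ variables. Since $q\le\ell\le2^J$, after adding zero polynomials they form at most $2\cdot2^J/q$ batches of level $0$. By Lemma~\ref{lm:batch}, evaluating them costs $O(2^{J+\ell_0})+\mu\ell^{O(1)}=O(2^\ell)$.
\end{proof}

\subsection{A Linear Time Algorithm for the Partial Transform}

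\begin{proof}[Proof of Theorem~\ref{thm:wht}]
By the transposition principle, it suffices to treat $W_I^\top$. Given $(z_a)_{a\in I}$, we must compute
\[
F(u)=\sum_{a\in I}z_a(-1)^{|a\cap u|}\qquad\text{for all }u\subseteq[\ell].
\]
Writing a bar for the complement in $[\ell]$, we have
\[
(-1)^{|a\cap u|}=(-1)^{|u|}(-1)^{|\bar a\cap u|}=(-1)^{|a|}(-1)^{|a\cap\bar u|}.
\]
We apply the first identity to the rows with $|a|>\ell/2$, and then the second to the points with $|u|>\ell/2$. With $O(n)$ additional gates, this reduces the problem to four instances in which every row satisfies $|a|\le\ell/2$ and $F(u)$ is needed only for $|u|\le\ell/2$. The sizes of all sets $u$ can be tabulated in $O(n)$ time. We now solve one such instance.

Choose a constant $\alpha\in(0,1/2)$ whose binary entropy is at most $\gamma/3$. Then $[\ell]$ has at most $n^{\gamma/3}$ subsets of size at most $\alpha\ell$. Expanding $(-1)^{|a\cap u|}=\prod_{i\in a}(1-2u_i)$ gives
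\[
F(u)=\sum_{T\in\calD}c_Tu^T,\qquad c_T=(-2)^{|T|}\sum_{a\in I:\ a\supseteq T}z_a,
\]
where $\calD$ is the family of all subsets of members of $I$. Call $T\in\calD$ \emph{large} if $|T|>(1/2-\alpha)\ell$, and \emph{small} otherwise. A large set arises from some $a\in I$ by deleting fewer than $\alpha\ell$ elements. Hence there are at most $n^{1-2\gamma/3}$ large sets. There are at most $\mu$ small sets, so $|\calD|\le n^{1-\Omega(1)}$.

\begin{description}
\item[Step 1:] List $\calD$ by a search downwards from $I$, and compute all $c_T$ by a trimmed zeta transform~\cite{BHKK}. Namely, set $y_T=z_T$ for $T\in I$ and $y_T=0$ for $T\in\calD\setminus I$. For $i=1,\dots,\ell$ in turn, add $y_T$ to $y_{T\setminus\{i\}}$ for every $T\in\calD$ that contains $i$. After round $i$, the value $y_T$ is the sum of $z_a$ over all $a\supseteq T$ with $a\setminus T\subseteq[i]$. At the end, $c_T=(-2)^{|T|}y_T$. This step costs $|\calD|\ell^{O(1)}=o(n)$.

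\item[Step 2:] Evaluate $\sum_{T\text{ small}}c_Tu^T$ at all points by Theorem~\ref{thm:eval}. This step costs $O(n)$.

\item[Step 3:] For each large $T$, add $c_T$ to the value at every $u\supseteq T$ with $|u|\le\ell/2$. Such a set $u$ has $|u\setminus T|<\alpha\ell$. So there are at most $n^{1-2\gamma/3}\cdot n^{\gamma/3}$ additions, which can be listed in $o(n)$ time.
\end{description}

After Step 3 we have $F(u)$ for every $u$ with $|u|\le\ell/2$, as required.
\end{proof}

\section{Dimension Reduction}
\label{sec:jl}

In this section, we prove Theorem~\ref{thm:jl} and its corollaries. The first stage of our transform is the subsampled randomized Hadamard transform of~\cite{AL13,KW}. The remaining stages remove its surplus rows. They spread the mass of the vector by repeated randomized transforms, in the spirit of~\cite{AL09,AR}.

A \emph{sign vector} has independent uniform $\pm1$ entries, and a \emph{sign diagonal} is the corresponding diagonal matrix. We use the following known results.

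\begin{fact}[\cite{RV08}; see {\cite[Theorem 4.1]{Dirksen}}]
\label{f:rip}
There is an absolute constant $C_1$ with the following property. Let $H$ be an orthogonal $N\times N$ matrix with entries $\pm N^{-1/2}$, where $2\le N\le n$. Let $I$ contain each row independently with probability $\nu/N$. If $k\ge2$, $\delta\in(0,1)$ and $\nu\ge C_1\delta^{-2}k\ln^4n$, then $\sqrt{N/\nu}\,H_I$ has the $(k,\delta)$-RIP with probability at least $1-n^{-2}$.
\end{fact}

\begin{fact}[{\cite[Theorem 3.1]{KW}}]
\label{f:kw}
Let $\Psi$ have the $(k,\delta)$-RIP, where $\delta<1/4$ and $k\ge40\ln(4/\eta)$. Let $D$ be a sign diagonal. For each unit vector $x$, we have $\big|\|\Psi Dx\|^2-1\big|\le4\delta$ with probability at least $1-\eta$.
\end{fact}

\begin{fact}[{\cite[Theorem 6.10]{BLM}}]
\label{f:convex}
Let $\sigma$ be a sign vector, and let $g$ be convex and $\lambda$-Lipschitz. For $v>0$, we have $\Pr[g(\sigma)>\mathbb{E}g(\sigma)+v]\le\exp(-v^2/(8\lambda^2))$.
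\end{fact}

\begin{fact}[{\cite[Theorem 2.1]{RV13}}]
\label{f:hw}
There is an absolute constant $c\in(0,1)$ such that, for a fixed matrix $M$, a sign vector $\sigma$ and $v>0$, we have
$\Pr\big[\,\big|\|M\sigma\|-\|M\|_F\big|>v\big]\le2\exp(-cv^2/\|M\|^2)$.
\end{fact}

\subsection{A Linear Time JL Transform}

Let $m_0=\lceil432\,t/(c\eps^2)\rceil$. Suppose that $G'$ has $m_0$ rows and independent uniform entries $\pm m_0^{-1/2}$. For a fixed unit vector $y$, we can write $G'y=M\sigma$ with $MM^\top=\Id/m_0$. So Fact~\ref{f:hw} gives
\begin{equation}
\label{eq:dense}
\Pr\big[\,\big|\|G'y\|-1\big|>\eps/2\big]\le\exp(-t)/2.
\end{equation}
This proves Theorem~\ref{thm:jl} for bounded $n$. From now on, $n$ is sufficiently large. By padding the input and decreasing $\gamma$, we assume that $n$ is a power of two and that $t/\eps^2\le n^{1-\gamma}$.

\topic{Parameters}
Set
\[
L=\ln n,\qquad\rho=n^{\gamma/16},\qquad s=\lceil\rho^3t\rceil,\qquad R=\lceil32/\gamma\rceil.
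\]
Let $d$ and $B$ be the powers of two with $n^{1-\gamma/2}\le d<2n^{1-\gamma/2}$ and $L^6\le B<2L^6$. Then $d\ge\rho^8t/\eps^2$, and therefore
\begin{equation}
\label{eq:slack}
s/d\le2\eps^2\rho^{-5}.
\end{equation}
We use freely that every fixed positive power of $\rho$ exceeds every fixed power of $L$. In particular, $sB\le d$. Divide $[d]$ into \emph{blocks} of $B$ consecutive coordinates. Let $W$ be the $n\times n$ Walsh--Hadamard matrix, and let $H$ be the $d\times d$ Walsh--Hadamard matrix divided by $\sqrt d$.

\topic{\textsf{LinearJL}}
All random choices below are independent, and $D_0,\dots,D_{R+1}$ are sign diagonals.

\begin{description}
\item[Step 1:] Let $I_1$ contain each row of $W$ with probability $d/(2n)$. Let $\Psi=\sqrt{2/d}\,W_{I_1}$, padded with zero rows to $d$ rows. If $m_0\le\rho$, return $A=G'\Psi D_0$, where $G'$ is an $m_0\times d$ matrix as in~\eqref{eq:dense}.

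\item[Step 2:] Let $I_2$ contain each row of $H$ with probability $1/2$. Define the orthogonal matrices
\[
U=2H_{I_2}^\top H_{I_2}-\Id,\qquad Q=HD_{R+1}\,(UD_R)\cdots(UD_1).
\]

\item[Step 3:] Let $G$ be block diagonal, with $B\times B$ blocks of independent uniform entries $\pm B^{-1/2}$. Let $I_3$ contain each row of $H$ with probability $2m_0/d$. Put $m=|I_3|$ and $\Phi=\sqrt{d/m}\,H_{I_3}$. Return
\[
A=\Phi\,G\,Q\,\Psi\,D_0.
\]
\end{description}
If $|I_1|>d$ in Step 1, or $m\notin[m_0,3m_0]$ in Step 3, we return a zero row instead.

We first fix the three index sets. They determine the event $\calE$ of Definition~\ref{def:jl}.

\begin{lemma}
\label{lm:event}
With probability at least $1-1/n$, the following hold. (If $m_0\le\rho$, only (a) applies.)
\begin{enumerate}
\item[(a)] $|I_1|\le d$, and $\Psi$ has the $(s,\eps/16)$-RIP.
\item[(b)] Every $s\times s$ submatrix of $U$ has norm at most $1/\rho$, and every entry of $U$ has magnitude at most $L/\sqrt d$.
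\item[(c)] $m_0\le m\le3m_0$, and $\|\Phi z\|\le\rho^2\|z\|$ for every $sB$-sparse vector $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that each of the six statements fails with probability at most $n^{-2}$. The bounds on $|I_1|$ and $m$ follow from Chernoff's inequality, since both expectations exceed $\rho$. The RIP in (a) follows from Fact~\ref{f:rip}, since $s/\eps^2\le2d/\rho^5$ by~\eqref{eq:slack}.

Similarly, $\rho^2s\le2d/\rho^3$, so $\sqrt2H_{I_2}$ has the $(2s,1/\rho)$-RIP. This says that all principal submatrices of $U$ of order $2s$ have norm at most $1/\rho$. Every $s\times s$ submatrix lies in one of them. Moreover, $U=H^\top DH$, where $D$ is the sign diagonal that equals $1$ exactly on $I_2$. So each entry of $U$ is an average of $d$ independent signs. By Hoeffding's inequality, the bound on the entries fails with probability at most $2d^2\exp(-L^2/2)$.

For (c), let $s'=\lfloor m_0/L^5\rfloor$, which is at least $2$ because $m_0>\rho$. By Fact~\ref{f:rip}, the matrix $\sqrt{d/(2m_0)}H_{I_3}$ has the $(s',1/2)$-RIP. If also $m\ge m_0$, then $\|\Phi z\|^2\le3\|z\|^2$ for $s'$-sparse $z$. Split an $sB$-sparse vector $z$ into $\lceil sB/s'\rceil$ disjoint $s'$-sparse pieces. The Cauchy--Schwarz inequality and $t\le m_0$ give
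\[
\|\Phi z\|^2\le3\lceil sB/s'\rceil\,\|z\|^2=O(\rho^3L^{11})\,\|z\|^2\le\rho^4\|z\|^2.\qedhere
\]
\end{proof}

In the next two lemmas, $m_0>\rho$, and the index sets are fixed and satisfy Lemma~\ref{lm:event}.

\begin{defn}[Spread Vector]
A unit vector $y\in\R^d$ is \emph{spread} if $\|y_K\|\le3\sqrt{sB/d}$ whenever $K$ is a union of $s$ blocks.
\end{defn}

\begin{lemma}
\label{lm:spread}
For each unit vector $z\in\R^d$, the vector $Qz$ is spread with probability at least $1-(R+1)\exp(-t)/n$.
\end{lemma}

\begin{proof}
Define the norm $\|v\|_{(s)}=\max_{|K|=s}\|v_K\|$. Consider one round $v\mapsto UDv$, applied to a fixed unit vector $v$ with $\|v\|_{(s)}=\beta$. Write $v=p+f$, where $p$ consists of the $s$ entries of largest magnitude. Then $\|p\|=\beta$ and $\|f\|_\infty\le\beta/\sqrt s$. By Lemma~\ref{lm:event}(b), we always have $\|UDp\|_{(s)}\le\beta/\rho$.

Each coordinate of $UDf$ is a weighted sum of independent signs, with variance at most $L^2/d$. The standard bound for the maximum of subgaussian variables gives
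\[
\mathbb{E}\|UDf\|_{(s)}\le\sqrt s\;\mathbb{E}\|UDf\|_\infty\le\sqrt s\cdot\frac{L}{\sqrt d}\sqrt{2\ln(2d)}\le L^2\sqrt{s/d}.
\]
As a function of the signs, $\|UDf\|_{(s)}$ is convex and $(\beta/\sqrt s)$-Lipschitz. We apply Fact~\ref{f:convex} with deviation $\beta/\rho$. Except with probability $\exp(-s/(8\rho^2))\le\exp(-\rho t/8)\le\exp(-t)/n$, we obtain
\[
\|UDv\|_{(s)}\le\frac2\rho\,\beta+L^2\sqrt{s/d}.
\]
Note that $(2/\rho)^R\le\rho^{-R/2}\le1/n$. Hence, except with probability $R\exp(-t)/n$, the vector $v=(UD_R)\cdots(UD_1)z$ satisfies $\|v\|_{(s)}\le3L^2\sqrt{s/d}$.

Fix such a $v$, and split it as $p+f$ again. Now
\[
\|HD_{R+1}p\|=\|p\|\le3L^2\sqrt{s/d}\le\sqrt{sB/d},\qquad\|f\|_\infty\le3L^2/\sqrt d.
\]
Let $K$ be a union of $s$ blocks. Then $H_KD_{R+1}f=M\sigma$, where $M=H_K\diag(f)$ and $\sigma$ is a sign vector. We have $\|M\|_F^2\le sB/d$ and $\|M\|^2\le9L^4/d$. By Fact~\ref{f:hw},
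\[
\Pr\Big[\|H_KD_{R+1}f\|>2\sqrt{sB/d}\Big]\le2\exp\Big(-\frac{csB}{9L^4}\Big)\le2\exp(-csL^2/9).
\]
There are at most $\exp(sL)$ choices of $K$. Since $s\ge t$, the union of these events has probability at most $\exp(-t)/n$. Outside this union, $Qz$ is spread by the triangle inequality.
\end{proof}

\begin{lemma}
\label{lm:last}
If $y$ is spread, then $\big|\|\Phi Gy\|-1\big|\le\eps/2$ with probability at least $1-\exp(-t)/2$.
\end{lemma}

\begin{proof}
Write $y=p+f$, where $p$ consists of the $s$ blocks of largest norm. Then $\|p\|^2\le9sB/d$, and each block of $f$ has squared norm at most $9B/d$.

The vector $Gp$ is $sB$-sparse, and $\|G\|\le\sqrt B$. By Lemma~\ref{lm:event}(c) and~\eqref{eq:slack},
\[
\|\Phi Gp\|\le\rho^2\sqrt B\cdot3\sqrt{sB/d}\le5B\eps\rho^{-1/2}\le\eps/8.
\]
Also $\|p\|\le\eps/8$ by~\eqref{eq:slack}, so $1-\eps/8\le\|f\|\le1$.

Write $\Phi Gf=M\sigma$, where $\sigma$ lists the signs in $G$. The coordinates of $Gf$ are independent and centered. The variance $v_j$ of coordinate $j$ is $1/B$ times the squared norm of the block of $f$ containing $j$. Thus $v_j\le9/d$ and $\sum_jv_j=\|f\|^2$. Comparing covariance matrices gives $MM^\top=\Phi\,\diag(v)\,\Phi^\top$. The columns of $\Phi$ have norm exactly $1$, and $\|\Phi\|^2=d/m$. Hence
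\[
\|M\|_F=\|f\|,\qquad\|M\|^2\le9/m.
\]
By Fact~\ref{f:hw}, we have $\big|\|\Phi Gf\|-\|f\|\big|\le\eps/4$, except with probability
\[
2\exp(-c\eps^2m/144)\le2\exp(-3t)\le\exp(-t)/2.
\]
The three errors add up to at most $\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jl}]
We first bound the running time. Since $|I_1|\le d\le n^{1-\gamma/3}$, Theorem~\ref{thm:wht} gives an integer circuit of size $O(n)$ for $W_{I_1}$. Up to scalars, the matrices $H$, $U$ and $\Phi$ have integer circuits of size $O(d\log d)$, by the ordinary fast transform. The matrices $G$ and $G'$ need $O(dB)$ and $O(d\rho)$ gates. All of these costs are $o(n)$.

So $A$ is a scalar times a product of $O(1)$ integer matrices with entries of magnitude at most $d$, and the product has an integer circuit of size $O(n)$. The transposition principle handles $A^\top$. All selection probabilities are multiples of $1/(2n)$, so sampling takes $O(n)$ time. The number of rows is at most $3m_0$.

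We now prove correctness. Let $\calE$ be the event of Lemma~\ref{lm:event}. Fix index sets in $\calE$ and a unit vector $x$. Since $s\ge40(t+\ln(4n))$, Fact~\ref{f:kw} shows that $\big|\|\Psi D_0x\|-1\big|\le\eps/4$, except with probability $\exp(-t)/n$. Fix such a $D_0$, and let $z=\Psi D_0x/\|\Psi D_0x\|$. If $m_0\le\rho$, apply~\eqref{eq:dense} to $z$. Otherwise, apply Lemma~\ref{lm:spread} to $z$ and then Lemma~\ref{lm:last} to $Qz$. In both cases we obtain
\[
1-\eps\le(1-\eps/4)(1-\eps/2)\le\|Ax\|\le(1+\eps/4)(1+\eps/2)\le1+\eps.
\]
The total failure probability is at most $((R+2)/n+1/2)\exp(-t)\le\exp(-t)$.
\end{proof}

\subsection{Compressive Sensing Recovery}

We pass from JL transforms to the RIP by the usual net argument~\cite{BDDW}.

\begin{proof}[Proof of Corollary~\ref{cor:rip}]
For each $\Omega\in\M$, take a $1/4$-net of the unit sphere of $\R^\Omega$ with at most $9^k$ points. Apply Theorem~\ref{thm:jl} with $\eps=\delta/6$ and $t=\ln|\M|+k\ln9+k$. With probability at least $1-1/n-\exp(-k)$, every net point $x$ satisfies $|x^\top(A^\top A-\Id)x|\le3\eps$. The largest absolute value of a quadratic form on the sphere is at most twice its largest absolute value on a $1/4$-net. Hence $A$ has the $(\M,6\eps)$-RIP.
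\end{proof}

For recovery we use the AM-IHT algorithm of~\cite{HIS15}. The next lemma is a special case of its analysis. Appendix~\ref{sec:app} gives a short proof with these constants.

\begin{lemma}
\label{lm:iht}
Let $\M_1,\M_2,\M_4$ be models such that, for $j=1,2$, the union of any two members of $\M_j$ belongs to $\M_{2j}$. Suppose that $A$ has the $(\M_4,1/30)$-RIP, that $x$ is a signal in $\M_1$, and that $y=Ax+e$. Starting from $x^0=0$, define
\[
g=A^\top(y-Ax^i),\qquad z=x^i+g_{\mathsf{Head}(g)},\qquad x^{i+1}=z_{\mathsf{Tail}(z)},
\]
where $\mathsf{Head}$ is a $0.999$-head oracle for $\M_2$ and $\mathsf{Tail}$ is a $2$-tail oracle for $\M_1$. Then $\|x-x^i\|\le2^{-i}\|x\|+20\|e\|$ for all $i$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
Take $\M_j=\T_{jk}$. A rooted subtree is described by listing, for each of its nodes in preorder, which children it keeps. So $\log|\T_{4k}|=O(k)$, and Corollary~\ref{cor:rip} gives a matrix with $O(k)$ rows and the $(\T_{4k},1/30)$-RIP. An iteration in Lemma~\ref{lm:iht} makes two multiplications and two oracle calls. The multiplications take $O(n)$ time by Corollary~\ref{cor:rip}, and the oracle calls take $O(n)$ time by~\cite[Theorem 9]{HJLW}.

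For plain sparsity, let $\M_j$ consist of all sets of size at most $jk$. Then $\log|\M_4|=O(k\log(n/k))=O(n^{1-\gamma/2})$, so Corollary~\ref{cor:rip} applies with $\gamma/2$. Both oracles are computed exactly by linear time selection.
\end{proof}

\section{A Lower Bound for Insensitive Circuits}
\label{sec:lower}

In this section, we view a circuit as a directed acyclic graph in which every node has at most two incoming and at most two outgoing wires. A node adds the values on its incoming wires. Each outgoing wire carries a fixed real multiple of that sum. There are $n$ input wires, which have no starting node, and $m$ output wires, which have no ending node. Every linear circuit can be put in this form with a constant factor increase in size.

For a wire $\omega$, let $\langle p_\omega,x\rangle$ be the value it carries on input $x$. Let $w_\omega\in\R^m$ be the change in the output caused by adding $1$ to this value.

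\begin{defn}[Sensitivity]
For a given sparsity $k$, the sensitivity of a circuit is the maximum of $|\langle p_\omega,x\rangle|\cdot\|w_\omega\|$ over all wires $\omega$ and all $k$-sparse unit vectors $x$.
\end{defn}

For example, suppose that at most one path joins each input to each output. This is the case for direct multiplication by a sparse matrix and for the pruned fast Walsh--Hadamard transform. Let $x'$ be the restriction of $x$ to the inputs that reach $\omega$. On the outputs reachable from $\omega$, the vector $Ax'$ equals $\langle p_\omega,x\rangle w_\omega$. So if $A$ has the $(k,1/2)$-RIP, the sensitivity is at most $\sqrt{3/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $S$ be the number of wires, and let $a_i$ be column $i$ of $A$. For each $i\in[n]$, define
\[
f_i(\omega)=(p_\omega)_i\,\langle w_\omega,a_i\rangle.
\]
We claim that $f_i$ is a flow. Consider a node whose sum is $\langle p,x\rangle$, and let $c_\omega$ be the multiplier on its outgoing wire $\omega$. Each incoming wire has influence $w=\sum_{\omega\text{ outgoing}}c_\omega w_\omega$ on the output. So the total inflow and the total outflow both equal $p_i\langle w,a_i\rangle$. The flow $f_i$ has value $\|a_i\|^2$ on input wire $i$, value $0$ on the other input wires, and value $A_{ji}^2$ on output wire $j$.

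For any set $K$ of at most $k$ indices, the Cauchy--Schwarz inequality and the RIP give
\[
\sum_{i\in K}|f_i(\omega)|\le\|(p_\omega)_K\|\cdot\sqrt{3/2}\,\|w_\omega\|\le2\kappa.
\]
Let $\tau=2\kappa/k$. Then fewer than $k$ indices satisfy $|f_i(\omega)|>\tau$, and hence
\begin{equation}
\label{eq:congestion}
\sum_{i:\ |f_i(\omega)|>\tau}|f_i(\omega)|\le2\kappa.
\end{equation}

Define the odd function $\phi(z)=z\ln\max\{1,|z|/\tau\}$. Consider at most four numbers $z_j$ with sum zero, and let $z^*=\max_j|z_j|$. If $z^*\le\tau$, then $\sum_j\phi(z_j)=0$. Otherwise,
\[
\Big|\sum_j\phi(z_j)\Big|=\Big|\sum_j\Big(\phi(z_j)-z_j\ln\frac{z^*}{\tau}\Big)\Big|\le\sum_{j:\ z_j\ne0}|z_j|\ln\frac{z^*}{|z_j|}\le2z^*,
\]
because each term of the last sum is at most $z^*/2$. We apply this at every node, for every $i$, to the inflows and the negated outflows. In the sum over all nodes, the internal wires cancel. Each wire meets at most two nodes, so~\eqref{eq:congestion} gives
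\begin{equation}
\label{eq:potential}
\sum_{i=1}^n\phi(\|a_i\|^2)-\sum_{j=1}^m\sum_{i=1}^n\phi(A_{ji}^2)\le8\kappa S.
\end{equation}

Put $\Lambda=1/(2\tau)=k/(4\kappa)\ge3$. Since $\|a_i\|^2\ge1/2$, the first sum in~\eqref{eq:potential} is at least $(n/2)\ln\Lambda$. In row $j$, fewer than $k$ entries satisfy $A_{ji}^2>\tau$. By the RIP, their squares add up to at most $3/2$. So the row contributes at most $\frac32\ln(3\Lambda)\le3\ln\Lambda$ to the second sum. As $m\le n/12$, we conclude that $8\kappa S\ge(n/4)\ln\Lambda$.
\end{proof}

In particular, every circuit of size $O(n)$ for such a matrix has sensitivity $\Omega(\log k)$. This applies to our circuits. It causes no loss of accuracy when they are evaluated in exact integer arithmetic, as described in Section~\ref{sec:model}.

\begin{thebibliography}{99}
\small

\bibitem{Ailon} N. Ailon. An $\Omega((n\log n)/R)$ lower bound for Fourier transform computation in the $R$-well conditioned model. arXiv:1403.1307, 2014.

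\bibitem{AC} N. Ailon and B. Chazelle. The fast Johnson--Lindenstrauss transform and approximate nearest neighbors. \emph{SIAM J. Comput.}, 2009.

\bibitem{AL09} N. Ailon and E. Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. \emph{Discrete Comput. Geom.}, 2009.

\bibitem{AL13} N. Ailon and E. Liberty. An almost optimal unrestricted fast Johnson--Lindenstrauss transform. \emph{ACM Trans. Algorithms}, 2013.

\bibitem{AR} N. Ailon and H. Rauhut. Fast and RIP-optimal transforms. \emph{Discrete Comput. Geom.}, 2014.

\bibitem{AlmanRao} J. Alman and K. Rao. Faster Walsh--Hadamard and discrete Fourier transforms from matrix non-rigidity. In \emph{STOC}, 2023.

\bibitem{AW} J. Alman and R. Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.

\bibitem{ABNNR} N. Alon, J. Bruck, J. Naor, M. Naor and R. Roth. Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs. \emph{IEEE Trans. Inform. Theory}, 1992.

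\bibitem{BGKL} L. Babai, A. G\'al, P. Kimmel and S. Lokam. Communication complexity of simultaneous messages. \emph{SIAM J. Comput.}, 2003.

\bibitem{BCDH} R. Baraniuk, V. Cevher, M. Duarte and C. Hegde. Model-based compressive sensing. \emph{IEEE Trans. Inform. Theory}, 2010.

\bibitem{BDDW} R. Baraniuk, M. Davenport, R. DeVore and M. Wakin. A simple proof of the restricted isometry property for random matrices. \emph{Constr. Approx.}, 2008.

\bibitem{BHKK} A. Bj\"orklund, T. Husfeldt, P. Kaski and M. Koivisto. Trimmed Moebius inversion and graphs of bounded degree. \emph{Theory Comput. Syst.}, 2010.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BCC} C. Bouillaguet, H.-C. Chen, C.-M. Cheng, T. Chou, R. Niederhagen, A. Shamir and B.-Y. Yang. Fast exhaustive search for polynomial systems in $\mathbb{F}_2$. In \emph{CHES}, 2010.

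\bibitem{BCS} P. B\"urgisser, M. Clausen and M. A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem{CRVW} M. Capalbo, O. Reingold, S. Vadhan and A. Wigderson. Randomness conductors and constant-degree lossless expanders. In \emph{STOC}, 2002.

\bibitem{Chiclana} R. Chiclana. Randomly permuted orthogonal products and fast dimension reduction. arXiv:2608.18557, 2026.

\bibitem{CDI} R. Cramer, I. Damg{\aa}rd and Y. Ishai. Share conversion, pseudorandom secret-sharing and applications to secure computation. In \emph{TCC}, 2005.

\bibitem{Dirksen} S. Dirksen. Tail bounds via generic chaining. \emph{Electron. J. Probab.}, 2015. arXiv:1309.3522.

\bibitem{FHL} O. N. Fandina, M. M. H{\o}gsgaard and K. G. Larsen. Barriers for faster dimensionality reduction. arXiv:2207.03304, 2022.

\bibitem{FIKW} I. Fosli, Y. Ishai, V. Kolobov and M. Wootters. On the download rate of homomorphic secret sharing. In \emph{ITCS}, 2022. arXiv:2111.10126.

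\bibitem{HIS14} C. Hegde, P. Indyk and L. Schmidt. Nearly linear-time model-based compressive sensing. In \emph{ICALP}, 2014.

\bibitem{HIS15} C. Hegde, P. Indyk and L. Schmidt. Approximation algorithms for model-based compressive sensing. \emph{IEEE Trans. Inform. Theory}, 2015.

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 2006.

\bibitem{HJLW} L. Huang, Y. Jin, J. Li and H. Wang. Improved algorithms for structured sparse recovery. arXiv:1701.05674, 2017.

\bibitem{JPSSS} V. Jain, N. Pillai, A. Sah, M. Sawhney and A. Smith. Fast and memory-optimal dimension reduction using Kac's walk. \emph{Ann. Appl. Probab.}, 2022.

\bibitem{JW} T. S. Jayram and D. Woodruff. Optimal bounds for Johnson--Lindenstrauss transforms and streaming problems with subconstant error. \emph{ACM Trans. Algorithms}, 2013.

\bibitem{JL} W. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 1984.

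\bibitem{KN} D. Kane and J. Nelson. Sparser Johnson--Lindenstrauss transforms. \emph{J. ACM}, 2014.

\bibitem{KB} R. Kannan and A. Bachem. Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. \emph{SIAM J. Comput.}, 1979.

\bibitem{KW} F. Krahmer and R. Ward. New and improved Johnson--Lindenstrauss embeddings via the restricted isometry property. \emph{SIAM J. Math. Anal.}, 2011.

\bibitem{LN} K. G. Larsen and J. Nelson. Optimality of the Johnson--Lindenstrauss lemma. In \emph{FOCS}, 2017.

\bibitem{LAS} E. Liberty, N. Ailon and A. Singer. Dense fast random projections and lean Walsh transforms. \emph{Discrete Comput. Geom.}, 2011.

\bibitem{LZ} E. Liberty and S. Zucker. The mailman algorithm: a note on matrix--vector multiplication. \emph{Inform. Process. Lett.}, 2009.

\bibitem{NN} J. Nelson and H. L. Nguyen. Sparsity lower bounds for dimensionality reducing maps. In \emph{STOC}, 2013.

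\bibitem{NPW} J. Nelson, E. Price and M. Wootters. New constructions of RIP matrices with fast multiplication and fewer rows. In \emph{SODA}, 2014.

\bibitem{OpenAI} OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RV08} M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.}, 2008.

\bibitem{RV13} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-Gaussian concentration. \emph{Electron. Commun. Probab.}, 2013.

\bibitem{Spielman} D. Spielman. Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans. Inform. Theory}, 1996.

\bibitem{SunXu} M. Sun and Z. Xu. Hadamard transforms for dimension reduction. arXiv:2610.25762, 2026.

\bibitem{YaoLiu} Z. Yao and S. Liu. A numerical refinement of an exact discrete Fourier transform bound. arXiv:2611.01257, 2026.

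\end{thebibliography}

\appendix

\section{Deferred Details of the Recovery Algorithm}
\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lm:iht}]
Every iterate is a signal in $\M_1$. So the residual $r=x-x^i$ is supported on some $\Omega\in\M_2$. Let $\Gamma=\mathsf{Head}(g)$ and $K=\Omega\cup\Gamma\in\M_4$. Since $g=A^\top Ar+A^\top e$, the RIP gives
\[
\|g_K-r\|\le\eta,\qquad\text{where }\eta=\|r\|/30+1.02\|e\|.
\]
In particular, $\|g_\Omega\|\le\|r\|+\eta$ and $\|g_{K\setminus\Omega}\|\le\eta$. The head guarantee $\|g_\Gamma\|\ge0.999\|g_\Omega\|$ implies
\[
\|g_K-g_\Gamma\|^2=\|g_\Omega\|^2+\|g_{K\setminus\Omega}\|^2-\|g_\Gamma\|^2\le\frac{(\|r\|+\eta)^2}{400}+\eta^2.
\]
Therefore
\[
\|x-z\|=\|r-g_\Gamma\|\le\eta+\frac{\|r\|+\eta}{20}+\eta\le\frac{\|r\|}{20}+3\eta.
\]
Because $x$ is a signal in $\M_1$, the tail guarantee gives $\|z-x^{i+1}\|\le2\|z-x\|$. Hence
\[
\|x-x^{i+1}\|\le3\|x-z\|\le\tfrac12\|x-x^i\|+10\|e\|.
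\]
The lemma follows by induction on $i$.
\end{proof}

\end{document}
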